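\documentclass[twoside,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\COrb}{\overline{\mathcal{O}}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\e}{\epsilon}

\begin{document}

\title{Non-existence of ground states in topology-preserving magnetic relaxation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\markboth{}{}

\section*{Abstract}

Arnold and Moffatt proposed to obtain stationary Euler flows of prescribed
topology by minimizing the energy of a divergence-free field among its images
under volume-preserving deformations. A minimizer is commonly expected once
current sheets are allowed. We prove that, in three dimensions, it need not
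exist, even among all $L^2$ limits of deformed fields. For the rigid rotation
of a hollow cylinder there is not even a local minimizer. On the flat torus,
fields without minimizer accumulate on every constant field in the $C^\infty$
topology. In a toroidal shell, we find a smooth field all of whose minimizing
sequences converge weakly to a field that does not solve the Euler equations.
In the opposite direction, from every smooth field on the torus that is nonzero
almost everywhere, weak stationary Euler flows with energy arbitrarily close to
the infimum are topologically accessible in Moffatt's sense.

\section{Introduction}

A vector field $B$ is frozen into an incompressible fluid of velocity $v$ when
\begin{equation}\label{TE}
\partial_tB+v\cdot\nabla B-B\cdot\nabla v=0,\qquad
\nabla\cdot v=\nabla\cdot B=0 .
\end{equation}
Then $B(t)$ is the image of its initial value $B^0$ under the flow of $v$, and
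its lines keep their topology. Its energy, the square of the $L^2$ norm,
evolves according to
\begin{equation}\label{EN}
\frac{d}{dt}\|B\|^2=2\int (B\otimes B):\nabla v .
\end{equation}
The right-hand side vanishes for every $v$ exactly when $B$ is a stationary
solution of the Euler equations, or ``equilibrium''. This led Arnold
\cite{Ar,AK} to the variational problem
\begin{equation}\label{AP}
m(B^0)=\inf_X\|X_*B^0\|^2,
\end{equation}
where $X$ runs over the volume-preserving deformations, and Moffatt
\cite{Mo,Mo2} to the idea of letting a dissipative law for $v$ carry out the
minimization. The magnetic relaxation equations studied by Brenier \cite{Br},
in which $v$ is the divergence-free part of $\nabla\cdot(B\otimes B)$, are the
steepest descent for (\ref{AP}) in the $L^2$ metric on velocities. The aim of
the whole program is to reach a stable equilibrium with the topology of $B^0$.

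Nobody expects this equilibrium to be smooth in general. Parker \cite{Pa} and
Moffatt argued that tangential discontinuities must form, and obstructions to
smooth equilibria were proved by Cieliebak and Volkov \cite{CV} and by Enciso
and Peralta-Salas \cite{EP}. These obstructions say nothing about discontinuous
fields. Let us therefore admit as a competitor \emph{every} strong $L^2$ limit
of fields $X_*B^0$. We may then hope for one of the following.
\begin{itemize}
\item[(A)] The infimum (\ref{AP}) is attained in this class.
\item[(B)] The class contains at least a local minimizer.
\item[(C)] Some minimizing sequence converges at least weakly to an equilibrium.
\end{itemize}
Property (A) implies the other two. It holds in the classical examples: the
eigenfields of the curl with lowest eigenvalue \cite{Ar}, and the rotation field
of a ball, whose energy can be brought to zero \cite{Fr}, so that the zero field
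is a minimizer in our class.

\medskip
We show that all three properties can fail for smooth fields in three space
dimensions. Property (B) fails for the rigid rotation
$$
B^0=(-x_2,x_1,0)
$$
of a hollow cylinder (Theorem \ref{cyl}). On the flat torus, (A) fails for
fields of the form
$$
B^0=(g(z),\,\alpha g(z),\,h(x,y))
$$
that are arbitrarily close to a constant in $C^\infty$ (Theorem \ref{tor}).
Property (C) fails in a smooth domain bounded by two nested tori, where we
compute the common weak limit of all minimizing sequences (Theorem
\ref{shell}). In each case the obstruction is not the formation of a current
sheet: it is energetically favourable for different families of lines to
interleave on finer and finer scales.

These statements do not depend on the law chosen for $v$. In the first example,
a relaxation process that converges in $L^2$ never ends at a local minimum of
the energy. In the second one, it cannot both converge in $L^2$ and reach the
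minimal energy. In the third one, if it reaches the minimal energy, then it
converges weakly to a field that is out of equilibrium.

What survives is the existence of equilibria. On the flat torus, for every
smooth $B^0$ that is nonzero almost everywhere and every $\e>0$, we find a
solution of (\ref{TE}) that converges in $L^2$ to an equilibrium of energy at
most $m(B^0)+\e$, whose flow is conjugate to that of $B^0$ (Theorem
\ref{exist}). By Theorem \ref{tor}, one cannot take $\e=0$.

\medskip
Let us compare with earlier work. Lower bounds for $m(B^0)$ are due to Arnold
and to Freedman and He \cite{FH}. Komendarczyk \cite{Ko} minimizes over the
\emph{weak} closure of the set of deformed fields, where the direct method
applies. Theorems \ref{tor} and \ref{shell} show that this can change the value
of the problem. For the evolution equations, see
\cite{Br,BFV,Ta,MN,CL}, where convergence to equilibrium is obtained for
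special classes of data. The result closest to Theorem \ref{exist} is that of
Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP}, who construct H\"older
continuous equilibria conjugate to any smooth field on the torus. They point
out that their scheme does not decrease the energy, as Moffatt required. We
borrow their idea of performing convex integration with diffeomorphisms. Our
equilibria are less regular than theirs, but have almost minimal energy.

The vertical compression in Section \ref{Scyl} is adapted from Shnirelman's
example of two volume-preserving maps of the cube that are not joined by a
shortest path \cite{Sh}, and the energy is first lowered there by Tayler's kink
displacement \cite{Tay}. Section \ref{Stor} uses skew products of Furstenberg's
type \cite{Fu}. In Section \ref{Sshell}, the lower bound combines the use of the
pressure as a multiplier, as in Brenier's least action principle \cite{Br2},
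with Mather's use of closed one-forms \cite{Ma}. The upper bound is in the
spirit of Anosov and Katok \cite{AnK}.

Two limitations should be stated. Our counterexamples are special, in that all
their lines have the same asymptotic direction up to sign. We do not know
whether (A) can fail on an open set of fields, or in a ball. Also, we make no
claim that the solutions of any particular relaxation equation are minimizing.

\section{Ground states and stable states of prescribed topology}

\subsection*{Preliminaries}

The domain $D$ is either the flat torus $\T^3$, with $\T=\R/\Z$, or a compact
region of $\R^3$ with piecewise smooth boundary. A \emph{deformation} is the
time-one map $X$ of a smooth time-dependent divergence-free field tangent to
each face of the boundary. Deformations form a group, which acts continuously on
$L^2$ by
$$
X_*B=(DX\,B)\circ X^{-1},\qquad \|X_*B\|^2=\int_D|DX\,B|^2 .
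$$
The last formula shows that (\ref{EN}) holds along a smooth flow even when $B$
is only in $L^2$.

\subsection*{Definition of ground states, stable states and equilibria}

\begin{Definition}
Let $B^0$ be smooth, divergence-free and tangent to the boundary. Let $\Orb$ be
the set of all $X_*B^0$, and $\COrb$ its closure for the norm of $L^2$.
\\
i) A minimizing sequence is a sequence $B_n\in\Orb$ with
$\|B_n\|^2\to m(B^0)$.
\\
ii) A ground state is a field $B\in\COrb$ with $\|B\|^2=m(B^0)$.
\\
iii) A stable state is a local minimizer of the energy on $\COrb$, for the
topology of $L^2$.
\\
iv) An equilibrium is a divergence-free field $B\in L^2$ such that
$\int (B\otimes B):\nabla w=0$ for every smooth divergence-free $w$ supported
in the interior of $D$.
\end{Definition}

A ground state exists if and only if some minimizing sequence converges
strongly. Ground states are stable. Stable states are equilibria, by
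(\ref{EN}) and the invariance of $\COrb$ under deformations.

\section{Absence of stable states for a rigid rotation}\label{Scyl}

We write $x=(x_h,x_3)$, $B=(B_h,B_3)$, and use polar coordinates $(r,\theta)$
for $x_h$.

\begin{Theorem}\label{cyl}
Let $D=A\times[0,1]$, with $A=\{1\le r\le2\}$, and $B^0=(-x_2,x_1,0)$. Then
$0<m(B^0)<\|B^0\|^2$, and there is no stable state. More precisely, every
$B\in\COrb$ is the starting point of a continuous path in $\COrb$ along which
the initial derivative of the energy is negative.
\end{Theorem}

\subsection*{Proof}
All lines of a field $B\in\Orb$ are $2\pi$-periodic and turn once around the
axis. Hence $\int B\cdot\nabla\theta=|D|$, and $m(B^0)>0$.

\medskip\noindent\emph{Step 1: the energy can be lowered.}
For a deformation $X$ we have $DX\,B^0=\partial_\theta X$, where
$\partial_\theta$ acts on Cartesian components. Also
$\|X_h\|=\|x_h\|=\|B^0\|$. So
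$$
\|X_*B^0\|^2-\|B^0\|^2=Q(X_h)+\|\partial_\theta X_3\|^2,\qquad
Q(Y)=\|\partial_\theta Y\|^2-\|Y\|^2 .
$$
Since $\partial_\theta^2x_h=-x_h$, we have $Q(X_h)=Q(X_h-x_h)$. Let $X$ be the
flow at time $t$ of the divergence-free field
$$
w=\big(a(r)c'(x_3),\;0,\;-a'(r)c(x_3)\cos\theta\big),\qquad
a\in C_c^\infty(1,2),\quad c\in C_c^\infty(0,1).
$$
The difference of energies is
$t^2\int(a'^2c^2\sin^2\theta-a^2c'^2)+O(t^3)$. Fixing $a\ne0$, then a rapidly
oscillating $c$, then a small $t$, we obtain $B^1\in\Orb$ with
$\|B^1\|<\|B^0\|$.

\medskip\noindent\emph{Step 2: two competitors can be stacked.}
For two fields $B,B'$ and $0<\tau<1$, set
$$
(B\#_\tau B')(x)=
\begin{cases}
(B_h,(1-\tau)B_3)\big(x_h,\frac{x_3}{1-\tau}\big), & x_3<1-\tau,\\[4pt]
(B'_h,\tau B'_3)\big(x_h,\frac{x_3-1+\tau}{\tau}\big), & x_3>1-\tau .
\end{cases}
$$
We claim that $B\#_\tau B'\in\COrb$ whenever $B,B'\in\COrb$. Suppose first that
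$B$ and $B'$ are produced from $B^0$ by velocity fields $v$ and $v'$ that vanish
near the top and the bottom of $D$. Then $v\#_\tau v'$ is smooth and
divergence-free. It produces $B\#_\tau B'$ from $B^0\#_\tau B^0=B^0$. As
$\#_\tau$ is continuous on $L^2\times L^2$, it remains to see that such fields
are dense in $\Orb$.

Let $v$ generate $X$. Choose a smooth nondecreasing $\zeta$, vanishing near $0$,
with $\zeta(s)=s$ for $s\ge1$. Put $\zeta_\e(x_3)=\e\zeta(x_3/\e)$ for
$x_3\le1/2$, and $\zeta_\e(1-x_3)=1-\zeta_\e(x_3)$. The field
$$
v^\e(t,x)=\big(\zeta_\e'(x_3)\,v_h,\;v_3\big)(t,x_h,\zeta_\e(x_3))
$$
is divergence-free and tangent to the boundary. It vanishes near the top and the
bottom, and equals $v$ where $d=\min(x_3,1-x_3)\ge\e$. Since
$|v^\e_3|\le Cd$, the function $d$ changes along its trajectories by a factor at
most $K=e^C$. So its time-one map $X^\e$ equals $X$ on $\{d>K\e\}$. The other
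trajectories stay in $\{d\le K^2\e\}$. There, in the variables $(x_h,d/\e)$, the
first derivatives of $v^\e$ are bounded uniformly in $\e$. As $B^0$ is
horizontal, $DX^\e B^0$ is uniformly bounded. Thus $X^\e_*B^0$ is uniformly
bounded and differs from $X_*B^0$ on a set of volume $O(\e)$. The claim follows.

The path $\tau\mapsto B\#_\tau B'$ is continuous in $L^2$ and starts at $B$. Its
energy is
$$
(1-\tau)\|B_h\|^2+(1-\tau)^3\|B_3\|^2+\tau\|B'_h\|^2+\tau^3\|B'_3\|^2,
$$
with derivative at $\tau=0$ equal to
\begin{equation}\label{slope}
\|B'_h\|^2-\|B_h\|^2-3\|B_3\|^2 .
\end{equation}

\medskip\noindent\emph{Step 3: if $B\in\COrb$ and $B_3=0$, then
$\|B\|\ge\|B^0\|$.}
Let $B_n\in\Orb$ converge to $B$, and let $\Phi_n^t$ be the flow of $B_n$. The
function $F_n=B_n\cdot\nabla\theta-1$ has zero mean on each line. Therefore
$$
u_n=\frac1{2\pi}\int_0^{2\pi}t\,F_n\circ\Phi_n^t\,dt
\quad\text{satisfies}\quad
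B_n\cdot\nabla u_n=F_n,\qquad |u_n|\le L_n+2\pi,
$$
where $L_n(x)$ is the length of the line through $x$. We have
$\int L_n=2\pi\int|B_n|\le C$. The indicator function $\chi_n$ of
$\{L_n\le M\}$ is invariant under $\Phi_n^t$. So, for every smooth $\varphi$ on
$D$, with no boundary condition,
$$
\int\chi_nu_n\,B_n\cdot\nabla\varphi=-\int\chi_nF_n\varphi .
$$
Let $u^M$ and $\chi^M$ be weak-$*$ limits in $L^\infty$ of $\chi_nu_n$ and
$\chi_n$, along a subsequence. Since $B_n$ converges \emph{strongly}, we get,
with $F=B\cdot\nabla\theta-1$,
\begin{equation}\label{slice}
\int B\cdot\nabla\varphi=0,\qquad
\int u^MB\cdot\nabla\varphi=-\int\chi^MF\varphi .
\end{equation}
Moreover $0\le\chi^M\le1$ and $\int(1-\chi^M)\le C/M$. Take $M=2^j$, so that
$\chi^M\to1$ almost everywhere. As $B_3=0$, for almost every $x_3$ the
identities (\ref{slice}) hold on the slice $A\times\{x_3\}$, for all these $M$
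and all $\varphi\in H^1(A)$.

On such a slice, the first identity gives $B=(\partial_2\psi,-\partial_1\psi)$,
where $\psi\in H^1(\R^2)$ vanishes for $r>2$ and equals a constant $\Psi$ for
$r<1$. In the second identity we take $\varphi=g(\psi)$, with $g$ and $g'$
bounded and continuous. The left-hand side vanishes. Letting $M\to\infty$, we
find
$$
\int_Ag(\psi)=\int_Ag(\psi)\,B\cdot\nabla\theta
=-\iint g(\psi)\,\partial_r\psi\,dr\,d\theta=2\pi\int_0^\Psi g .
$$
The choice $g=1$ gives $\Psi=3/2$. So, on $A$, $\psi$ has the same distribution
as $(4-r^2)/2$, the stream function of $B^0$. The P\'olya--Szeg\H o inequality
states that symmetric decreasing rearrangement does not increase the Dirichlet
integral of a nonnegative function in $H^1(\R^2)$. It gives
$\int_A|B|^2\ge\int_A|B^0|^2$, and we integrate in $x_3$.

\medskip
Now let $B\in\COrb$. If $B_3\neq0$, then (\ref{slope}) is negative for $B'=B$.
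If $B_3=0$, it is negative for $B'=B^1$, by Steps 1 and 3. The theorem is
proved.

\section{Absence of ground states near constant fields on the torus}\label{Stor}

\begin{Theorem}\label{tor}
Assume $D=\T^3$. Every $C^\infty$ neighbourhood of every constant field contains
a nowhere vanishing divergence-free field $B^0$ without ground state. All
minimizing sequences converge weakly to the mean value $\omega$ of $B^0$, whereas
$m(B^0)>|\omega|^2$.
\end{Theorem}

\subsection*{Proof}
We first work near $e_1=(1,0,0)$, with coordinates $(x,y,z)$.

\medskip\noindent\emph{Step 1: the field.}
Let $q_k=2^{k!}$ and fix a large integer $K$. For $k\ge K$, set
$$
\alpha=\sum_{j\ge K}\frac1{q_j},\qquad
p_k=\sum_{j=K}^k\frac{q_k}{q_j}\in\Z,\qquad
\e_k=q_k\alpha-p_k\in(0,2q_k^{-k}).
$$
Choose smooth functions $u_k$ on $\R$ with $u_k(t+1)=u_k(t)+1$ and
$|u_k^{(n)}|\le C_n4^{kn}$ for $n\ge1$, which take integer values outside a set
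of measure $4^{-k}$ per period. The series
$$
h(x,y)=\sum_{k\ge K}\e_k\,u_k'(q_ky-p_kx)
$$
converges in $C^\infty$, and its sum tends to $0$ there as $K\to\infty$. Its mean
value is $\beta=\sum_k\e_k=\sum_{j\ge K}s_j/q_j$, where
$s_j=\sum_{K\le k<j}q_k$.

The components of $\omega=(1,\alpha,\beta)$ are rationally independent. Indeed,
suppose $a\alpha+b\beta\in\Z$, with $a,b\in\Z$. Then
$q_k\sum_{j>k}(a+bs_j)/q_j$ is an integer of size $O(q_k^2/q_{k+1})$, so it
vanishes for large $k$. Hence $a+bs_j=0$ for large $j$, and $a=b=0$.

For a small $\delta>0$, put
$$
W=(1,\alpha,h(x,y)),\qquad \tau=1+\delta\cos2\pi z,\qquad
\Phi_0(x,y,z)=\Big(x,y,z+\frac{\delta}{2\pi}\sin2\pi z\Big).
$$
We define $B^0=\Phi_{0*}(W/\tau)$. This field is $(g(z),\alpha g(z),h(x,y))$,
with $g=(1/\tau)\circ\Phi_0^{-1}$. It is divergence-free, has mean $\omega$, and
tends to $e_1$ as $K\to\infty$ and $\delta\to0$.

Let $W_t$ be the flow of $W$, and $\tau^T=\frac1T\int_0^T\tau\circ W_t\,dt$. By
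the ergodic theorem, $\tau^T$ converges boundedly almost everywhere to
$\bar\tau$, the orthogonal projection of $\tau$ on invariant functions. We claim
that $\bar\tau$ is not constant. The smooth functions
$$
U_n=\exp2\pi i\Big(z-\sum_{K\le k\le n}u_k(q_ky-p_kx)\Big)
$$
satisfy $W\cdot\nabla U_n\to0$ uniformly. By the Borel--Cantelli lemma, they
converge almost everywhere to $U=e^{2\pi iz}V(x,y)$, where $|V|=1$, and $V=1$ on
a set of measure at least $2/3$. So $U$ is invariant, $\int U=0$, and
$\int\bar\tau U=\int\tau U=\frac\delta2\int V\ne0$. The claim follows. As
$\int\bar\tau=1$, Jensen's inequality gives
$$
\Lambda=\int\frac1{\bar\tau}>1 .
$$

\medskip\noindent\emph{Step 2: lower bound.}
Since $\alpha$ is irrational, every line of $W$, lifted to $\R^3$, has asymptotic
velocity $\omega$. So almost every line of $W/\tau$ has asymptotic velocity
$\omega/\bar\tau$. The lifts of $\Phi_0$ and of any deformation $X$ stay at a
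bounded distance from the identity. Therefore the time average of $B=X_*B^0$
along its own lines is $f_X\omega$, with
$f_X=(1/\bar\tau)\circ(X\circ\Phi_0)^{-1}$. The Jacobian of $\Phi_0$ is $\tau$,
so
$$
\int f_X=\int\frac{\tau}{\bar\tau}=1,\qquad
\int f_X^2=\int\frac{\tau}{\bar\tau^2}=\Lambda .
$$
Time averaging is an orthogonal projection, whence
\begin{equation}\label{pyth}
\|X_*B^0\|^2=\Lambda|\omega|^2+\|X_*B^0-f_X\omega\|^2 .
\end{equation}

\medskip\noindent\emph{Step 3: upper bound.}
Fix $T$, and let $\tau_\lambda=(1-\lambda)\tau+\lambda\tau^T$ for
$0\le\lambda\le1$. We have
$$
\partial_\lambda\tau_\lambda=W\cdot\nabla q,\qquad
q=\int_0^T(1-t/T)\,\tau\circ W_t\,dt .
$$
As in Moser's argument \cite{Mos}, the flow $S_\lambda$ of $-qW/\tau_\lambda$
carries the density $\tau$ to $\tau_\lambda$. It moves points along the lines of
$W$, so it preserves the closed flux two-form of $W$. Thus
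$S_{\lambda*}(W/\tau)=W/\tau_\lambda$.

The maps $W_t$ send vertical circles to vertical circles by translations, so
$\tau_\lambda-1$ has zero mean in $z$. Let $\mathcal I$ denote the primitive in
$z$ with zero mean. Choose a trigonometric polynomial $H(x,y)$ such that
$|h-\beta-(\partial_x+\alpha\partial_y)H|\le1/T$, and set
$$
\Phi_\lambda(x,y,z)=\big(x,\,y,\,z+\mathcal I(\tau_\lambda-1)-\lambda H\big).
$$
This diffeomorphism has Jacobian $\tau_\lambda$. So
$X_\lambda=\Phi_\lambda\circ S_\lambda\circ\Phi_0^{-1}$ is a volume-preserving
isotopy starting at the identity. Now $W\cdot\nabla$ commutes with $\mathcal I$,
and $W\cdot\nabla\tau^T=(\tau\circ W_T-\tau)/T$. Hence
$D\Phi_1W=\omega+O(1/T)$ uniformly, and
$$
\|X_{1*}B^0\|^2=\int\frac{|D\Phi_1W|^2}{\tau^T}\longrightarrow
\Lambda|\omega|^2\qquad(T\to\infty).
$$

\medskip
So $m(B^0)=\Lambda|\omega|^2>|\omega|^2$. By (\ref{pyth}), every weak limit point
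of a minimizing sequence has the form $f\omega$, with $\int f=1$. It is
divergence-free, so $\omega\cdot\nabla f=0$, and $f=1$ by rational independence.
Thus every minimizing sequence converges weakly to $\omega$, and none converges
strongly.

Finally, the proof is unchanged if the Euclidean norm is replaced by
$|M\,\cdot\,|$, with $M\in SL_3(\Z)$. So it applies to the fields $cM_*B^0$,
$c>0$. The vectors $cMe_1$ are dense in $\R^3$, which completes the proof.

\section{Minimizing sequences whose weak limit is not an equilibrium}
\label{Sshell}

\begin{Theorem}\label{shell}
There are a smooth axisymmetric domain $D\subset\R^3$, bounded by two nested
tori, and smooth divergence-free fields $B^0$ and $\overline B$, tangent to the
boundary, with the following properties. Every minimizing sequence converges
weakly to $\overline B$, we have $0<\|\overline B\|^2\le m(B^0)/4$, and
$\overline B$ is not an equilibrium.
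\end{Theorem}

\subsection*{Proof}
We start from a thin equilibrium that vanishes on its outer wall and winds in
the same irrational direction on all its tori. It is constructed in the
Appendix.

\begin{Lemma}\label{thin}
Near a torus of revolution in $\R^3$ there are smooth coordinates
$(s,\theta_1,\theta_2)\in(-s_0,s_0)\times\T^2$, in which the volume is a constant
multiple of $ds\,d\theta_1d\theta_2$, an irrational $\alpha$, and a field
$W=c_0(\partial_{\theta_1}+\alpha\partial_{\theta_2})$, with $c_0>0$, such that
the following holds. The tori $\Sigma_a=\{s=a\}$ and the field $W$ are
axisymmetric, and $B^*=sW$ satisfies
$$
B^*\cdot\nabla B^*=\nabla p,\qquad p=P(s)+\tfrac12|B^*|^2 ,
$$
for a smooth function $P$. With $\nu=\nabla s/|\nabla s|$, the function
$\kappa=\nu\cdot(W\cdot\nabla W)$ is positive. For small $a>0$, $p$ is not
constant on $\Sigma_a$.
\end{Lemma}

We take $D=\{0\le s\le s_1\}$, with $s_1$ small. Below, $c$ and $C$ denote
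positive constants that do not depend on $s_1$.

\medskip\noindent\emph{Step 1: a family of closed forms.}
For $0\le a\le s_1$, the one-form dual to $B^*$ restricts to a closed form on
$\Sigma_a$. Indeed, $\operatorname{curl}B^*\times B^*=\nabla P$ shows that
$\operatorname{curl}B^*$ is tangent to $\Sigma_a$ if $a>0$. Pull this form back
by the nearest point projection from $D$ to $\Sigma_a$. We get a closed form
$\eta_a$ on $D$, which we identify with a vector field. It depends smoothly on
$a$ and equals $B^*$ on $\Sigma_a$. We claim that
\begin{equation}\label{calib}
p(x)-\tfrac12|\eta_a(x)|^2\ge P(a)+c\,a\,(s(x)-a)^2,\qquad x\in D .
\end{equation}
Write $x=x_0+t\nu_0$, with $x_0\in\Sigma_a$ and $\nu_0=\nu(x_0)$. Let
$S=-D\nu(x_0)$ be the shape operator of $\Sigma_a$. Then
$\eta_a(x)=(I-tS)^{-1}B^*(x_0)$. At $x_0$ we have $|B^*|\le Ca$ and
$SB^*\cdot B^*=\nu_0\cdot(B^*\cdot\nabla B^*)=\nu_0\cdot\nabla p$. So
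$$
\tfrac12|\eta_a(x)|^2=\tfrac12|B^*(x_0)|^2+t\,\nu_0\cdot\nabla p(x_0)+O(a^2t^2).
$$
On the segment $[x_0,x]$ we have $c\le\nu_0\cdot\nabla s\le C$. Hence the
segment lies in $D$, $|t|\ge c|s(x)-a|$, and $s\ge ca$ on its first half. Since
$\nabla p=s^2\,W\cdot\nabla W$ and $\kappa>0$, we have on the segment
$$
\nabla^2p(\nu_0,\nu_0)=2s\,(\nu_0\cdot\nabla s)\;\nu_0\cdot(W\cdot\nabla W)
+O(s^2)\ge cs .
$$
By Taylor's formula, $p(x)\ge p(x_0)+t\,\nu_0\cdot\nabla p(x_0)+cat^2$. For
small $s_1$ the error $O(a^2t^2)$ is absorbed, and (\ref{calib}) follows.

\medskip\noindent\emph{Step 2: the field and the lower bound.}
Let $f:[0,s_1]\to[-s_1,s_1]$ be the smooth increasing map that carries the
Lebesgue measure to $\big(\frac12+\frac{a}{4s_1}\big)da$. For every continuous
$g$,
\begin{equation}\label{dist}
\int_Dg(|f(s)|)=\int_Dg(s),\qquad
\int_D\operatorname{sign}f(s)\;g(|f(s)|)=\int_D\frac{s}{2s_1}\,g(s).
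\end{equation}
We set $B^0=f(s)W$. For $B=X_*B^0$, let $a(x)$ and $\sigma(x)$ be the absolute
value and the sign of $f(s(X^{-1}x))$, and let $\eta(x)=\eta_{a(x)}(x)$. Then
\begin{equation}\label{cycle}
\int_D\sigma B\cdot\eta=\|B^*\|^2 .
\end{equation}
To see this, change variables by $X$. The torus $\Sigma_b$ contributes
$$
a\int_{\T^2}(X^*\eta_a)(W)(b,\theta)\,d\theta,\qquad a=|f(b)| .
$$
This depends only on $a$ and on the cohomology class in $\T^2$ of
$X^*\eta_a|_{\Sigma_b}$, and that class depends neither on $X$ nor on $b$.
Evaluating it with $X$ the identity and on $\Sigma_a$, we find
$\int_{\T^2}|B^*(a,\theta)|^2d\theta$. Integration in $b$, with (\ref{dist}),
gives (\ref{cycle}).

By (\ref{dist}) again, $2\int(p-P(a))=2\int(p-P(s))=\|B^*\|^2$. Together with
(\ref{cycle}) and (\ref{calib}), this yields
\begin{equation}\label{gap}
\begin{split}
\|B\|^2-\|B^*\|^2&=\|\sigma B-\eta\|^2+2\int\big(p-\tfrac12|\eta|^2-P(a)\big)\\
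&\ge\|\sigma B-\eta\|^2+c\int a\,(s-a)^2 .
\end{split}
\end{equation}

\medskip\noindent\emph{Step 3: upper bound.}
We show that the tori can be reordered according to the value of $|f|$. Let
$\Xi=(\Xi_1,\Xi_2)$ be the time-one map of a Hamiltonian $H(t,s,\vartheta)$
compactly supported in the cylinder $(0,s_1)\times\T$. We can choose it so that
\begin{equation}\label{sort}
|f|\circ(\Xi^{-1})_1-s\quad\text{is arbitrarily small in }L^2 .
\end{equation}
Indeed, cut $(0,s_1)\times(0,1)$ into $n$ equal strips, according to $s$, and
sort them by the value of $|f|$ at their centres. Since $|f|$ and $s$ have the
same distribution, the sorted function is within $O(1/n)$ of $s$. After
shrinking the strips slightly, we have finitely many disjoint closed rectangles
of equal area in an open rectangle. It is classical that any permutation of them
is realized by a compactly supported area-preserving flow (see \cite{Mos,BG}),
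and such a flow is Hamiltonian.

Take integers $j$ and $q\ge1$ with $q\alpha-j$ small, and put
$\vartheta=q\theta_2-j\theta_1$. The field
$H_\vartheta\,\partial_s-q^{-1}H_s\,\partial_{\theta_2}$ is divergence-free in
$D$. It generates the deformation
$$
X(s,\theta_1,\theta_2)=\Big(\Xi_1(s,\vartheta),\;\theta_1,\;
\theta_2+\frac{\Xi_2(s,\vartheta)-\vartheta}{q}\Big).
$$
As $W\cdot\nabla s=0$ and $W\cdot\nabla\vartheta=c_0(q\alpha-j)$, we get
$$
X_*B^0=f\big((\Xi^{-1})_1(s,\vartheta)\big)\,W+O(|q\alpha-j|),
$$
with a constant that depends on $\Xi$ but not on $j,q$. The map
$(s,\theta_1,\theta_2)\mapsto(s,\vartheta)$ preserves the measure. Letting
$q\alpha-j\to0$ and using (\ref{sort}), we obtain
$m(B^0)\le\|sW\|^2$. So, by (\ref{gap}), $m(B^0)=\|B^*\|^2$.

\medskip\noindent\emph{Step 4: the weak limit.}
Let $B_n$ be a minimizing sequence, with corresponding $a_n$ and $\sigma_n$. By
(\ref{gap}), $\int a_n(s-a_n)^2\to0$. As $a_n$ has the distribution of $s$, it
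follows that $a_n\to s$ in measure. Thus $\eta_{a_n(x)}(x)\to B^*(x)$ in $L^2$,
and (\ref{gap}) gives
$$
\|B_n-\sigma_nB^*\|\to0 .
$$
Every weak limit point is therefore $\bar\sigma B^*$, where $\bar\sigma$ is a
weak-$*$ limit point of $\sigma_n$. This field is divergence-free and $\alpha$ is
irrational, so $\bar\sigma$ depends only on $s$. For continuous $g$, by
(\ref{dist}),
$$
\int\bar\sigma\,g(s)=\lim\int\sigma_n\,g(a_n)=\int\frac{s}{2s_1}\,g(s).
$$
So the whole sequence converges weakly to
$$
\overline B=\frac{s}{2s_1}\,B^*,
$$
and $0<\|\overline B\|^2\le\|B^*\|^2/4$. Finally
$\overline B\cdot\nabla\overline B=(s/2s_1)^2\nabla p$. Its curl is a nonzero
multiple of $s\,\nabla s\times\nabla p$, which does not vanish identically, by the
last assertion of Lemma \ref{thin}. So $\overline B$ is not an equilibrium.

\section{Existence of equilibria with almost minimal energy}

\begin{Theorem}\label{exist}
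Assume $D=\T^3$. Let $B^0$ be smooth, divergence-free and nonzero almost
everywhere, and let $\e>0$. There is a smooth solution $(B,v)$ of (\ref{TE}) on
$[0,\infty)\times D$, with $B(0)=B^0$, such that:
\\
i) $B(t)$ converges in $L^2$ to an equilibrium $B^\infty$, and
$\|B^\infty\|^2\le m(B^0)+\e$;
\\
ii) the function $t\mapsto\|B(t)\|^2$ has finite total variation;
\\
iii) the flow $X_t$ of $v$ converges uniformly to a volume-preserving
homeomorphism, which maps almost every trajectory of $B^0$ to a trajectory of
$B^\infty$, with the same parametrization.
\end{Theorem}

Convergence together with ii) is Moffatt's definition of topological
accessibility \cite{Mo}, as recalled in \cite{CL}. The field $v$ is built for the
purpose and does not obey a constitutive law.

\subsection*{Proof}
Let $\nabla^sw$ be the symmetric part of $\nabla w$. For an integrable field $T$
of symmetric matrices, put
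$$
[T]=\sup\Big\{\int T:\nabla w\;;\;w\in C^\infty,\;\nabla\cdot w=0,\;
|\nabla^sw|\le1\Big\}\le\|T\|_{L^1}.
$$
The function $\N(B)=[B\otimes B]$ is continuous on $L^2$ and, among
divergence-free fields, vanishes exactly at equilibria.

\medskip\noindent\emph{Step 1: for each $\delta>0$ there is $B\in\Orb$ with
$\|B\|^2\le m(B^0)+\delta$ and $\N(B)\le2\delta$.}
We follow the proof of Ekeland's principle \cite{Ek}. Call
$\int\|\nabla^sv\|_\infty dt$ the length of the flow of $v$. Write $X'\prec X$ if
$X'\circ X^{-1}$ is the endpoint of a flow whose length $L$ satisfies
$$
\|X'_*B^0\|^2\le\|X_*B^0\|^2-\delta L .
$$
Start from $X_0$ with energy at most $m(B^0)+\delta$. Choose $X_{k+1}\prec X_k$
with energy within $2^{-k}$ of the infimum over all $X\prec X_k$. Let
$B_k=X_{k*}B^0$. The energies decrease and the lengths are summable. So, for
$k\ge j$, the map $X_k\circ X_j^{-1}$ and its inverse are
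$e^{\delta_j}$-Lipschitz, with $\delta_j\to0$.

Along a subsequence, $X_k$ converges uniformly to a volume-preserving
bi-Lipschitz map $X$, and $DX_kB^0\rightharpoonup DX\,B^0$ in $L^2$. Since
$|DX\,B^0|\ge e^{-\delta_j}|DX_jB^0|$ almost everywhere, this convergence is
strong. Hence $B_k\to B'=X_*B^0$ in $L^2$ along the subsequence.

Suppose $\N(B')>\delta$. By (\ref{EN}), there are a deformation $Y$, of length at
most some $t>0$, such that $\|Y_*B'\|^2<\|B'\|^2-2\delta t$. The same inequality
holds for infinitely many $B_k$. For these $k$ we have $Y\circ X_k\prec X_k$, and
so $\|B_{k+1}\|^2\le\|B_k\|^2-2\delta t+2^{-k}$. This contradicts the convergence
of the energies. Thus $\N(B')\le\delta$, and some $B_k$ has the required
properties.

\medskip\noindent\emph{Step 2: for $B\in\Orb$ and $\eta>0$, there are
$b_1,b_2,b_3\in L^2$ with}
\begin{equation}\label{stress}
\Big[B\otimes B+\sum_ib_i\otimes b_i\Big]\le\eta,\qquad
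\sum_i\|b_i\|^2\le5\,\N(B).
\end{equation}
By the Hahn--Banach theorem, there is a measure $M$, with values in symmetric
matrices and total mass $\N(B)$, such that
$\int\nabla w:(B\otimes B\,dx+dM)=0$ for all smooth divergence-free $w$. Mollify
this identity. For a fine enough mollification $M'$ of $M$, we get
$[B\otimes B+M']\le\eta$. Adding a scalar matrix field does not change
$[\,\cdot\,]$. The matrix $M'+|M'|I$ is nonnegative, with trace at most $5|M'|$.
A measurable diagonalization gives (\ref{stress}).

\medskip\noindent\emph{Step 3: iteration.}
The next lemma is proved in the Appendix.

\begin{Lemma}\label{wave}
Let $B$ be smooth and nonzero almost everywhere on $\T^3$, let $b\in L^2$ and
$\eta>0$. There is a smooth volume-preserving flow $(Y_t)_{0\le t\le1}$, which
moves points by at most $\eta$, such that $B_t=Y_{t*}B$ satisfies
$$
\|B_t-B\|\le\|b\|+\eta,\qquad
\int_0^1\Big|\frac d{dt}\|B_t\|^2\Big|dt\le\|b\|^2+\eta,
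$$
$$
[B_1\otimes B_1-B\otimes B-b\otimes b]\le\eta .
$$
\end{Lemma}

Let $B^{(0)}$ be given by Step 1. Suppose that $B^{(n)}\in\Orb$ satisfies
$\N(B^{(n)})\le2\delta\,4^{-n}$. Like all fields in $\Orb$, it is nonzero almost
everywhere. Apply Step 2, and then Lemma \ref{wave} to $b_1,b_2,b_3$ in turn,
with $\eta$ small. We reach $B^{(n+1)}\in\Orb$ with
$\N(B^{(n+1)})\le2\delta\,4^{-n-1}$. The path stays within
$C\sqrt\delta\,2^{-n}$ of $B^{(n)}$, and the variation of the energy along it is
at most $C\delta\,4^{-n}$. We also take $\eta$ so small that the total
deformation and its inverse change by at most $2^{-n}$, uniformly, during this
stage.

We concatenate the path from $B^0$ to $B^{(0)}$ and all these paths,
reparametrizing time so that $v$ is smooth. Then $B(t)$ converges to some
$B^\infty$ with $\N(B^\infty)=0$ and $\|B^\infty\|^2\le m(B^0)+C\delta$. This
gives i) and ii). Both $X_t$ and $X_t^{-1}$ converge uniformly, so the limit
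$X_\infty$ is a volume-preserving homeomorphism. If $\Phi^s$ is the flow of
$B^0$, then, after lifting to $\R^3$,
$$
X_t(\Phi^sx)-X_t(x)=\int_0^sB\big(t,X_t(\Phi^{s'}x)\big)\,ds' .
$$
As $B(t)\circ X_t\to B^\infty\circ X_\infty$ in $L^2$, we can pass to the limit
for almost every $x$. This proves iii).

\section{Appendix}

\subsection{A thin toroidal equilibrium without shear}
We prove Lemma \ref{thin}. Let $(R,\varphi,Z)$ be cylindrical coordinates, and
write
$$
R=2+e^{-y}\cos\ell,\qquad Z=e^{-y}\sin\ell,\qquad \rho=e^{-2y}.
$$
The metric is $\rho\,(d\ell^2+dy^2)+R^2d\varphi^2$. An axisymmetric field
$\pm\nabla\psi\times\nabla\varphi+F(\psi)\nabla\varphi$ solves
$\operatorname{curl}B\times B=\nabla P(\psi)$ if the Grad--Shafranov equation
$$
\partial_\ell\frac{\psi_\ell}{R}+\partial_y\frac{\psi_y}{R}
=-\rho R\,\frac{dP}{d\psi}-\frac\rho R\,F\frac{dF}{d\psi}
$$
holds. We look for $\psi=s^2/2$, $F=s\mu(s)$, $P=-s^2\lambda(s)/2$. The level
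sets of $s$ will be graphs $y=h(s,\ell)$, with $h(0,\ell)=0$. Put $k=h_s$ and
$N=1+h_\ell^2$. In the variables $(s,\ell)$, the equation multiplied by $2s$
reads
$$
\frac{2s}{k}\Big(\partial_s\frac{sN}{Rk}-s\,\partial_\ell\frac{h_\ell}{R}\Big)
=\rho R\,(s^2\lambda)'-\frac\rho R\,(s^2\mu^2)' .
$$
Its left-hand side equals
$\partial_s\frac{s^2N}{Rk^2}-s^2\partial_\ell\frac{2h_\ell}{Rk}
+s^2\frac Nk(R^{-1})_y$. So the equation is
\begin{equation}\label{GS}
\partial_s(s^2\mathcal A)=s^2(\partial_\ell\mathcal B+\mathcal C),
\end{equation}
$$
\mathcal A=\frac N{Rk^2}-\rho R\lambda+\frac\rho R\mu^2,\qquad
\mathcal B=\frac{2h_\ell}{Rk},
$$
$$
\mathcal C=-\frac Nk(R^{-1})_y-k(\rho R)_y\lambda+k(\rho/R)_y\mu^2 ,
$$
where $R$, $\rho$ and their $y$-derivatives are evaluated at $y=h$. In the
coordinates $(s,\ell,\varphi)$, the volume is $\rho Rk\,ds\,d\ell\,d\varphi$ and
the field is $sW$, with
$$
W=\frac1{\rho Rk}\,\partial_\ell+\frac\mu{R^2}\,\partial_\varphi .
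$$
We require that
\begin{equation}\label{constr}
T=\int_0^{2\pi}\rho Rk\,d\ell,\qquad
\alpha=\frac\mu{2\pi}\int_0^{2\pi}\frac{\rho k}R\,d\ell
\end{equation}
do not depend on $s$. Then
$$
\theta_1=\frac1T\int_0^\ell\rho Rk,\qquad
\theta_2=\frac1{2\pi}\Big(\varphi-\mu\int_0^\ell\frac{\rho k}R\Big)+\alpha\theta_1
$$
are coordinates on $\T^2$, the volume is $2\pi T\,ds\,d\theta_1d\theta_2$, and
$W=T^{-1}(\partial_{\theta_1}+\alpha\partial_{\theta_2})$.

\medskip
At $s=0$ we must have $\mathcal A=0$, that is,
$k=(\lambda R^2-\mu^2)^{-1/2}$ with $R=2+\cos\ell$. Inserting this in
(\ref{constr}) defines a map $(\lambda,\mu)\mapsto(T,\alpha)$. At $(1,0)$ its
Jacobian matrix is diagonal and invertible. For these values, on the torus
$\{y=0\}$, $W$ is the unit field along the meridians, $\kappa=1$ and
$|\nabla s|=R$. Note that $\kappa$ on this torus is its second fundamental form
evaluated on $W$. By continuity, we can fix a small $\mu_0>0$ such that, at
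$(1,\mu_0)$, the Jacobian matrix is invertible, $\alpha$ is irrational,
$\kappa>0$, and $\kappa/|\nabla s|$ is not constant. This fixes $T$, $\alpha$ and
$k_0=(R^2-\mu_0^2)^{-1/2}$.

We solve (\ref{GS})--(\ref{constr}) by the method of majorants, in the Banach
algebra form used for Cauchy--Kovalevskaya theorems (cf. \cite{Wa}). Let
$\mathcal X$ be the space of real series $f=\sum_{j\ge0}f_j(\ell)t^j$, periodic
in $\ell$, with finite norm
$$
\|f\|_{\mathcal X}=\sum_{j,n\ge0}\frac{j!\,\varrho^n}{(j+n)!}\,
\sup|\partial_\ell^nf_j| .
$$
Let $\mathcal Y$ be the subspace of series independent of $\ell$. Leibniz's rule
and $\binom j{j_1}\binom n{n_1}\le\binom{j+n}{j_1+n_1}$ show that $\mathcal X$ is
a Banach algebra. Its elements are smooth functions for $|t|<1$. We fix
$\varrho>0$ so small that $k_0^{\pm1}$ and $(2+\cos\ell)^{\pm1}$ belong to
$\mathcal X$. Consider the operators
$$
J_1(f_jt^j)=\frac{f_jt^{j+1}}{j+1},\qquad J_3(f_jt^j)=\frac{f_jt^{j+1}}{j+3}.
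$$
From the definition of the norm, $J_i$ and $J_i\partial_\ell$ are bounded on
$\mathcal X$, with norms at most $1$ and $1/\varrho$. With $s=\delta t$, we have
$h=\delta J_1k$ and $h_\ell=\delta J_1\partial_\ell k$, and (\ref{GS}) becomes
\begin{equation}\label{fix}
\mathcal A-\delta\,J_3\partial_\ell\mathcal B-\delta\,J_3\mathcal C=0 .
\end{equation}
Equations (\ref{fix}) and (\ref{constr}) are built from bounded linear maps,
products, exponentials and inverses. So they define a smooth map of
$(\delta,k,\lambda,\mu)\in\R\times\mathcal X\times\mathcal Y^2$ into
$\mathcal X\times\mathcal Y^2$, near its zero $(0,k_0,1,\mu_0)$. At this point the
derivative of (\ref{fix}) in $k$ is the multiplication by $-2/(Rk_0^3)$, which is
invertible. After $k$ is eliminated, the derivative of (\ref{constr}) is the
constant Jacobian matrix considered above, acting on $\mathcal Y^2$. The
implicit function theorem gives a solution for small $\delta>0$. Its value at
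$t=0$ is $(k_0,1,\mu_0)$, by local uniqueness applied to the constant terms.

We thus obtain the field of Lemma \ref{thin} for small $|s|$. Finally, $p=0$ on
$\Sigma_0$ and $\nu\cdot\nabla p=s^2\kappa$. So
$$
p=\frac{s^3}3\,\frac{\kappa}{|\nabla s|}\Big|_{\Sigma_0}+O(s^4),
$$
which is not constant on $\Sigma_a$ for small $a>0$.

\subsection{Oscillations that preserve the topology}
We prove Lemma \ref{wave}. Let $\eta'>0$. Suppose that $B(x_0)\ne0$ and that the
unit vector $\zeta$ is not parallel to $B(x_0)$. Then there is a unit vector
$\xi\perp\zeta$ such that
\begin{equation}\label{angle}
0<|\xi\cdot B|<\eta'
\end{equation}
near $x_0$. By density and Vitali's covering theorem, we may therefore assume
that $b$ is supported in finitely many disjoint small cubes, with the following
form in each of them: $b=a(x)\zeta$, where $a$ is smooth with compact support in
the cube, $\zeta$ and $\xi$ are constant orthogonal unit vectors, and
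(\ref{angle}) holds in the cube.

In each cube, let $A=\sqrt2\,a/(\xi\cdot B)$. Let $Y_t$ be the flow of
$$
w=\lambda^{-2}\operatorname{curl}\big(A\cos(\lambda\xi\cdot x)\;\xi\times\zeta\big)
=\lambda^{-1}A\sin(\lambda\xi\cdot x)\,\zeta+O(\lambda^{-2}),
$$
where $\lambda\to\infty$ while all other quantities are fixed. Along
trajectories, both $x$ and $\lambda\xi\cdot x$ change by $O(1/\lambda)$. Also
$Dw=A\cos(\lambda\xi\cdot x)\,\zeta\otimes\xi+O(1/\lambda)$, and
$(\zeta\otimes\xi)^2=0$. So, uniformly,
$$
DY_t=I+tA\cos(\lambda\xi\cdot x)\,\zeta\otimes\xi+O(1/\lambda),
$$
$$
B_t=B+tb_\lambda+O(1/\lambda),\qquad
b_\lambda=\sqrt2\cos(\lambda\xi\cdot x)\,b .
$$
We have $\|b_\lambda\|\to\|b\|$ and $b_\lambda\rightharpoonup0$. By (\ref{EN}),
$$
\frac d{dt}\|B_t\|^2=2\int(B+tb_\lambda)\cdot b_\lambda+O(1/\lambda)
\longrightarrow2t\|b\|^2
$$
uniformly in $t$. This gives the first two estimates. Next, up to
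$O(1/\lambda)$, the matrix $B_1\otimes B_1-B\otimes B-b\otimes b$ equals
$$
\cos(2\lambda\xi\cdot x)\,b\otimes b
+\sqrt2\cos(\lambda\xi\cdot x)\,(B\otimes b+b\otimes B).
$$
By (\ref{angle}), replacing $B$ here by $B-(\xi\cdot B)\xi$ causes an error at
most $4\eta'\|b\|_{L^1}$ in $L^1$. What remains is a finite sum of terms
$\cos(n\lambda\xi\cdot x)\,T(x)$, with $n=1,2$, where $T$ is smooth and symmetric
and $T\xi=0$. For a test field $u$ of zero mean,
$$
\int\cos(n\lambda\xi\cdot x)\,T:\nabla u
=-\int\cos(n\lambda\xi\cdot x)\,(\nabla\cdot T)\cdot u
=O(1/\lambda)\,\|u\|_{H^1},
$$
after one more integration by parts. On the torus,
$\|u\|_{H^1}\le C\|\nabla^su\|_{L^2}$. So these terms tend to zero for
$[\,\cdot\,]$. Choosing $\eta'$ small and then $\lambda$ large completes the
proof.

\end{document}
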